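\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\title{Two-colorability of nonuniform hypergraphs beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\expt}{\mathbb{E}}
\newcommand{\prob}{\mathrm{Pr}}
\newcommand{\minedge}{s_{\min}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{abstract}
A uniformly random red--blue coloring of a hypergraph $H$ has on average $q(H)=\sum_e 2^{1-|e|}$ monochromatic edges.
Duraj, Gutowski and Kozik proved that if all edges have at least $k$ vertices and $q(H)\leq\delta\log k$, for a small constant $\delta>0$, then $H$ is two colorable.
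We replace $\delta\log k$ by $k^{\beta_0}$, for every $\beta_0<\sqrt{13}-3=0.6055\ldots$ and all large $k$.
Thus, with no upper bound on the sizes of the edges, we pass the bound $\Omega(\sqrt{k/\log k})$ that Radhakrishnan and Srinivasan obtained for uniform hypergraphs.
The proof minimizes an entropy potential over fractional colorings and examines its second derivative at the minimum.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{hypergraph} $H=(V,E)$ consists of a finite set $V$ and a family $E$ of its subsets, called edges.
It is \emph{two colorable}, or has \emph{Property B}, if its vertices can be painted red and blue so that no edge is monochromatic.
It is \emph{$k$-uniform} if all its edges have $k$ vertices.

Erd\H{o}s and Hajnal \cite{EH61} asked for the least number $m(k)$ of edges in a $k$-uniform hypergraph without Property B.
A random construction of Erd\H{o}s \cite{Erd64} gives $m(k)=O(k^2)\cdot 2^k$.
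Radhakrishnan and Srinivasan \cite{RS00} proved that $m(k)=\Omega(\sqrt{k/\log k})\cdot 2^k$, and Cherkashin and Kozik \cite{CK15} found a short proof of this bound.

When the edges have different sizes, one counts them with weights.
Put $q(H)=\sum_{e\in E}2^{1-|e|}$ and $\minedge(H)=\min_{e\in E}|e|$, and let $g(k)$ be the infimum of $q(H)$ over hypergraphs with $\minedge(H)\geq k$ that are not two colorable.
Answering a question from \cite{Erd63,EL75}, Beck \cite{Beck78} showed that $g(k)=\Omega(\log^* k)$.
Duraj, Gutowski and Kozik \cite{DGK18} raised this to $\Omega(\log k)$, which a recent paper of Ryn and Kozik \cite{RK26} still lists as the best known bound.
Stronger results were obtained under additional assumptions.
Shabanov \cite{Sha15} reached $\Omega(\sqrt k)$ for simple hypergraphs, and Radhakrishnan and Srinivasan \cite{RS21} reached bounds such as $2^{\Omega(\sqrt{\log k})}$ for hypergraphs that are locally almost uniform.
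In the other direction $g(k)=O(k^2)$, with the best constant due to Cherkashin \cite{Che23}.
We prove the following.

\begin{theorem}
\label{thm:main}
Let $\beta_0<\sqrt{13}-3$ and let $k$ be sufficiently large.
Then every hypergraph $H$ with $\minedge(H)\geq k$ and $q(H)\leq k^{\beta_0}$ is two colorable.
In particular, $g(k)\geq k^{3/5}$ for all large $k$.
\end{theorem}

The proof uses several known ideas.
Weighting an edge by its probability of becoming monochromatic goes back to Erd\H{o}s and Selfridge \cite{ES73}, and intersecting pairs of a red and a blue edge are the central objects in \cite{RS00,CK15}.
Moving a fractional coloring while avoiding a few dangerous directions is a standard method in discrepancy theory, see \cite{LM15,PV23}.
We also adapt the pinning lemma of Montanari \cite{Mon08} and of Raghavendra and Tan \cite{RT12}.

\section{Basic notions and the potential}

\subsection{Tools}

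We need the following case of the lopsided local lemma (\cite{ES91}, see also \cite[Section 6]{MT10}).

\begin{lemma}
\label{lem:lll}
Color the vertices independently, with arbitrary biases.
Consider finitely many events, each saying that a given set is monochromatic in a given color.
Write $A\sim A'$ if the two colors differ and the two sets intersect.
If there are numbers $X_A\in(0,1)$ with $\prob[A]\leq X_A\prod_{A'\sim A}(1-X_{A'})$ for all $A$, then with positive probability none of the events occurs.
\end{lemma}

We write $\Ent$ for entropy and $\KL$ for relative entropy, both with natural logarithms.
We use Pinsker's inequality and the Gibbs inequality $\Ent(\mu)+\sum_i\mu(i)\ln b_i\leq\ln\sum_i b_i$.

The symbol $\|\cdot\|$ denotes the Euclidean norm or the operator norm, $\preceq$ is the positive semidefinite order, $P_X$ is the projection onto the coordinates in $X$, and $\one_v$ is a standard basis vector.
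For a family of vectors $f_i$ with weights $x_i\geq0$ we put $\Gr(f)=\sum_i x_if_if_i^\top$.

\begin{lemma}
\label{lem:matrix}
\leavevmode
\begin{enumerate}
\item[(a)] $\big(\sum_i x_i\ip{z}{f_i}\ip{g_i}{z'}\big)^2\leq z^\top\Gr(f)z\cdot z'^\top\Gr(g)z'$.
\item[(b)] If $m$ is a positive vector with $\sum_u|N_{vu}|m_u\leq Am_v$ for all $v$ and $\sum_v|N_{vu}|m_v\leq A'm_u$ for all $u$, then $\|N\|\leq\sqrt{AA'}$.
\item[(c)] If $0\preceq B\preceq I$ and $P$ is an orthogonal projection, then
$z^\top PBz-\|PBz\|^2\geq-\frac14\|z-Pz\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the Cauchy--Schwarz inequality and (b) is the Schur test.
For (c) let $P'=I-P$.
Since $z^\top Bz\geq\|Bz\|^2$, the left side is at least $\|P'Bz\|^2-\ip{P'z}{P'Bz}\geq-\frac14\|P'z\|^2$.
\end{proof}

\subsection{Preliminaries}

Assume that $\minedge(H)\geq k$ and $q(H)\leq k^{\beta_0}$, and that $H$ is not two colorable.
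We may take $\beta_0\geq1/2$.
Fix constants $\beta_0<\beta<\alpha_0<\sqrt{13}-3$, and then a constant $\epsilon>0$ that is small in terms of $\alpha_0-\beta$.
The letter $C$ stands for absolute constants.
The notation $O(\cdot)$, $o(\cdot)$ refers to $k\to\infty$.
It may depend on the four fixed constants, and it is uniform in everything else.
Relations between vectors are meant coordinatewise.
Put
\[
 \ell=\ln k,\qquad \gamma=\ell^{-60},\qquad \eta=\ell^{-4},\qquad p_0=\exp(-\ell^3).
\]

A \emph{clause} $e$ is an edge together with a color $c(e)\in\{+1,-1\}$, so each edge gives two clauses.
We write $e\sim e'$ if $e$ and $e'$ intersect and have different colors.
A clause is \emph{short} if $|e|\leq\exp(\ell^2)$, and \emph{long} otherwise.

A \emph{fractional coloring} is a vector $p\in[0,1]^V$.
Put $p_v^+=p_v$, $p_v^-=1-p_v$, $a_v^c=1-p_v^c$ and $\sigma_v=p_v(1-p_v)$.
For a clause $e$ we abbreviate $p_{e,v}=p_v^{c(e)}$ and $a_{e,v}=a_v^{c(e)}$, and we let
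\[
 w_e=\prod_{v\in e}p_{e,v}.
\]
The clause is \emph{alive} if $w_e>0$.
As $H$ is not two colorable, some clause is always alive.

\subsection{The potential}

The potential is built from three ingredients.

\begin{enumerate}
\item \textbf{Sizes.}
Fix a smooth function $h$ on $[0,1]$ with $h(0)=h(1)=0$ and $-2\leq h''\leq0$, such that $h''=-2$ on $[2\epsilon,1-2\epsilon]$ and $h''=0$ outside $(\epsilon,1-\epsilon)$.
Let $\hat h(x)=h(x)/x$, extended continuously to $0$.
Integration gives
\[
 (1-8\epsilon)(1-x)\leq\hat h(x)\leq1-x,\qquad -1\leq\hat h'\leq0.
\]
The \emph{size} $s_e=\sum_{v\in e}\hat h(p_{e,v})$ measures the undecided part of an alive clause.
Let $\beta_e=\beta\ell/\ln|e|$.
Then $\beta_e\leq\beta$, and $\beta_e\leq1/\ell$ for long clauses.

\item \textbf{Markings.}
A \emph{marking} is a partition of the clauses into classes, each of a single color, together with a vector $t_Z\in[0,1]^V$ for every class $Z$.
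With $Z(e)$ the class of $e$, put
\[
 y_e=\sum_{v\in e}a_{e,v}\,t_{Z(e)}(v),\qquad D_e=\sum_{v\in V}a_{e,v}\,t_{Z(e)}(v)^2 .
\]
The \emph{weight} of $e$ is $\omega_e=w_e\exp(-\Gamma_e(s_e,y_e))$, where
\[
 \Gamma_e(s,y)=\beta_e\ln(s+\gamma^{-5})-\exp(-\gamma^2y).
\]

\item \textbf{Conflicts.}
Let $\zeta(x)=(x+p_0)^{-\eta}$, so that $\zeta=1+o(1)$ on $[0,1]$.
Define $K(e,e')=\sum_{v\in e\cap e'}\zeta(p_{e,v})$ if $e\sim e'$, $K(e,e)=1/\ell$, and $K(e,e')=0$ otherwise.
For a distribution $\mu$ on the clauses let $\kappa_e=\sum_{e'}K(e,e')\mu(e')$.
\end{enumerate}

A \emph{state} consists of a fractional coloring, a marking and a number $\alpha\in[\alpha_0,2/3]$.
Put $\alpha_e=\alpha$ for short clauses and $\alpha_e=\epsilon$ for long ones.
For a distribution $\mu$ on the alive clauses, and $e$ drawn from $\mu$, let
\[
 \Psi(\mu)=\Ent(\mu)+\gamma\Ent(Z(e))+\expt\big[\ln\omega_e+\gamma^2D_e+\alpha_e\ln\kappa_e\big].
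\]
The \emph{potential} of the state is
\[
 \Phi=\ell^2(\alpha-\alpha_0)+\max_\mu\Psi(\mu).
\]

Each function $\mu(e)\ln(\kappa_e/\mu(e))$ is concave in $\mu$ and $\alpha_e\leq2/3$, so $\Psi-\frac13\Ent$ is concave.
Hence the maximizer $\mu$ is unique, it is positive on all alive clauses, and
\begin{equation}
\label{eq:strong}
 \Psi(\mu')\leq\Psi(\mu)-\tfrac13\KL(\mu'\|\mu)\qquad\text{for all }\mu'.
\end{equation}
By the implicit function theorem, $\mu$ and $\Phi$ depend smoothly on $\alpha$, on the vectors $t_Z$, and on those $p_v$ that lie in $(0,1)$.
First derivatives of $\Phi$ can be computed with $\mu$ held fixed.

\subsection{Main result}

Theorem \ref{thm:main} follows from two propositions, both proved under the assumptions above.

\begin{prop}
\label{prop:range}
In every state $\max_\mu\Psi(\mu)\geq-3\ell$.
The potential attains its minimum, and this minimum is at most $C-(\beta-\beta_0)\ell$.
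\end{prop}

\begin{prop}
\label{prop:min}
In a state of minimum potential, some alive clause $e$ satisfies $\sum_{v\in e}a_{e,v}/p_{e,v}<1$.
\end{prop}

Indeed, such a clause has $w_e\geq\exp(-1)$ and $s_e\leq1$.
The point mass at $e$ then gives $\Phi\geq-1-\ln(1+\gamma^{-5})-\ln\ell=-O(\ln\ell)$.
For large $k$ this contradicts Proposition \ref{prop:range}, and the theorem follows.

The idea behind Proposition \ref{prop:min} is that a random perturbation of $p$ tends to shrink $s_e$ and $\kappa_e$ at the same rate.
As $\alpha>\beta$, this should lower the potential.
The maximizer $\mu$, however, profits from the fluctuations.
We suppress the harmful fluctuations on the lightly loaded vertices, and we perturb the other vertices faster.

\section{Analysis}

\subsection{The range of the potential}

\begin{proof}[Proof of Proposition \ref{prop:range}]
Let $\kappa'_e=\mu(e)+\sum_{e'\sim e}\mu(e')\leq1$.
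We have $\kappa_e\geq\kappa'_e/\ell$ and $\Gamma_e\leq\beta_e\ln(2|e|)\leq\ell$.
Therefore $\Psi\geq\Psi'-2\ell$, where
\[
 \Psi'(\mu)=\Ent(\mu)+\expt\big[\ln w_e+\tfrac23\ln\kappa'_e\big].
\]
Let $\mu$ maximize $\Psi'$, with value $\Lambda$, and put $X_e=\mu(e)/(3\kappa'_e)\in(0,1/3]$ for alive $e$.
All partial derivatives of $\Psi'$ at $\mu$ are equal, and averaging them with respect to $\mu$ gives
\[
 \ln\frac{w_e}{\mu(e)}+\frac23\ln\kappa'_e+2X_e+2\sum_{e'\sim e}X_{e'}=\Lambda+\frac23 .
\]
Thus $w_e\leq3\exp(\Lambda+\frac23)X_e\prod_{e'\sim e}(1-X_{e'})$.
If $\Lambda\leq-2$, Lemma \ref{lem:lll} yields a proper coloring.
So $\Lambda>-2$, which proves the first claim.

For a fixed distribution on all clauses, $\Psi$ is a continuous function of the state with values in $[-\infty,\infty)$.
Hence $\Phi$ is lower semicontinuous on the compact space of states, and it has a minimum.

To bound the minimum, take $\alpha=\alpha_0$ and the marking with two classes and $t_Z=0$.
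Choose the $p_v$ independently from $\{0,\frac12,1\}$ with probabilities $\frac14,\frac12,\frac14$, and write $\expt_p$ for the expectation.
With $F(j)=\exp(-\Gamma_e(j\hat h(\frac12),0))$, Jensen's inequality gives
\[
 \expt_p\,\omega_e=2^{-|e|}\,\expt F(\mathrm{Bin}(|e|,\tfrac12))\leq C2^{-|e|}|e|^{-\beta_e}=C2^{-|e|}k^{-\beta}.
\]
So $A:=\sum_e\expt_p\,\omega_e\leq Ck^{\beta_0-\beta}$.

Let $e,e'$ have different colors and $j\geq0$ common vertices.
Then $\omega_e\omega_{e'}=0$ unless $p_v=\frac12$ on $e\cap e'$, an event of probability $2^{-j}$.
Conditioning on it makes the two weights independent.
It does not increase their means, because $F$ is decreasing.
Hence $\expt_p[2^j\omega_e\omega_{e'}]\leq\expt_p\,\omega_e\cdot\expt_p\,\omega_{e'}$.
By Markov's inequality, for some $p$ we have $\sum_e\omega_e\leq3A$, and the sum of $2^j\omega_e\omega_{e'}$ over all such pairs is at most $3A^2$.
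For this $p$,
\[
 \sum_{e,e'}\omega_e\omega_{e'}\exp\big(K(e,e')/2\big)\leq21A^2 .
\]
The Gibbs inequality for $\mu\otimes\mu$ now gives $\Ent(\mu)+\expt[\ln\omega_e+\kappa_e/4]\leq\ln A+C$ for every $\mu$.
Since $\alpha_e\ln\kappa_e\leq\kappa_e/4+1$, we get $\Phi\leq\ln A+C$.
\end{proof}

\subsection{Optimality conditions}

From now on we fix a state of minimum potential and its maximizer $\mu$.
The word ``clause'' means an alive clause, and $\expt$ refers to $e$ drawn from $\mu$.

By Proposition \ref{prop:range}, $\alpha=\alpha_0+O(1/\ell)$.
We may therefore increase $\alpha$, and so $\ell^2+\sum_{e\text{ short}}\mu(e)\ln\kappa_e\geq0$.
Short clauses have $\ln\kappa_e\leq\ell^2+1$, and Markov's inequality gives
\begin{equation}
\label{eq:floor}
 \mu\big(\{e\text{ short}:\kappa_e<2\exp(-\ell^3)\}\big)=o(1).
\end{equation}

Let $V^*$ be the set of vertices that lie in a clause and have $0<p_v<1$.
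All vectors and matrices below are indexed by $V^*$.
Let $r_Z(v)=\prob[v\in e\mid Z(e)=Z]$.
The derivative of $\Psi$ in $t_Z(v)$ is at least $\gamma^2a_v^c\mu(Z)(2t_Z(v)-r_Z(v))$, where $c$ is the color of $Z$.
By minimality $t_Z\leq r_Z$ on $V^*$, and hence
\begin{equation}
\label{eq:Omega}
 \expt\,y_e\leq\Omega:=\expt\sum_{v\in V^*}a_{e,v}\,r_{Z(e)}(v)^2 .
\end{equation}

Put $\phi^c(v)=\sqrt{a_v^c/p_v^c}$, and let $\phi_e$ agree with $\phi^{c(e)}$ on $e$ and vanish elsewhere.
Since $\phi^+(v)\phi^-(v)=1$, clauses of different colors satisfy $\ip{\phi_e}{\phi_{e'}}=|e\cap e'|$.
Suppose that Proposition \ref{prop:min} fails, that is, $\|\phi_e\|\geq1$ for every clause.
Define
\begin{gather*}
 m^c=\sum_{c(e)=c}\mu(e)\phi_e,\qquad m=\max(m^+,m^-),\qquad d_e=\ip{\phi_e}{m},\\
 x_e=\mu(e)/d_e,\qquad \pi_e(v)=\phi_e(v)m_v/d_e .
\end{gather*}
Then $\pi_e$ is a distribution on $e$, and $x_e\leq x_e\|\phi_e\|^2\leq1$.
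Let
\[
 B^c=\sum_{c(e)=c,\ e\text{ short}}x_e\phi_e\phi_e^\top,\qquad
 \hat B^c=\sum_{c(e)=c}\frac{\alpha_e}{\alpha}\,x_e\phi_e\phi_e^\top .
\]
We write $B_e=B^{-c(e)}$ and $\hat B_e=\hat B^{-c(e)}$.
The matrix $\sum_{c(e)=c}x_e\phi_e\phi_e^\top$ maps $m$ to $m^c\leq m$.
By Lemma \ref{lem:matrix}(b),
\[
 0\preceq B^c\preceq\hat B^c\preceq I,\qquad\|\hat B^c-B^c\|\leq2\epsilon .
\]
Let $x_v^c$ be the sum of $x_e$ over the short clauses of color $c$ that contain $v$.
Put $\nu^c(v)=m_v\phi^c(v)x_v^c$ and $\nu=\nu^++\nu^-$.
The total mass of $\nu$ is $\theta:=\mu(\{e\text{ short}\})$.
Finally, let $T$ be the diagonal matrix with
\[
 T_{vv}=\sum_{e\ni v}\mu(e)\,\frac{\beta_e\,a_{e,v}\,|h''(p_{e,v})|}{s_e+\gamma^{-5}},
 \qquad\text{so that}\qquad
 \tr T\leq\frac{2\beta\theta}{1-8\epsilon}+o(1).
\]

\begin{lemma}
\label{lem:second}
There are vectors $\psi_e$ and $\xi_e$, a matrix $R\succeq0$ with $\tr R\leq C\gamma^2(1+\Omega)$, and a number $\rho=\frac{\alpha}{2(1-\alpha)}+o(1)$ with the following properties.
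\begin{enumerate}
\item[(a)] We have $m^c=(1+o(1))m$, $\kappa_e=(1+o(1))d_e$, $\psi_e=(1+o(1))\phi_e$, and
\[
 |\xi_e-\hat B_e\psi_e|\leq o(1)\,(\hat B_e\psi_e+x_e\psi_e).
\]
\item[(b)] Let $W$ be the diagonal matrix with entries $W_v=\expt\,\psi_e(v)^2$. Then
\[
 Q=\expt\big[\psi_e\psi_e^\top-\alpha(\psi_e\xi_e^\top+\xi_e\psi_e^\top)+2\alpha\rho\,\xi_e\xi_e^\top\big]-W+T+R
\]
is positive semidefinite, and
\[
 \tr Q\geq\frac{\gamma\Omega}{8}+\frac{\eta}{8}\sum_{c,v}\frac{\nu^c(v)\,a_v^c}{p_v^c+p_0}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a vector $z$ and move $p$ along a line with velocity $\dot p_v=\sqrt{\sigma_v}\,z_v$.
Then $\dot s_e=-c(e)\ip{s'_e}{z}$ and $\dot y_e=-c(e)\ip{y'_e}{z}$, where $s'_e$ and $y'_e$ are supported on $e$ and
\[
 s'_e(v)=\sqrt{\sigma_v}\,|\hat h'(p_{e,v})|\leq\phi_e(v),\qquad y'_e(v)=\sqrt{\sigma_v}\,t_{Z(e)}(v)\leq\phi_e(v).
\]
Write $\Gamma_s,\Gamma_y,\Gamma_{ss},\Gamma_{yy}$ for the partial derivatives of $\Gamma_e$.
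The first derivative of $\ln\omega_e$ is $c(e)\ip{\psi_e^0}{z}$, where
\[
 \psi_e^0=\phi_e+\Gamma_ss'_e+\Gamma_yy'_e=(1+o(1))\phi_e.
\]
Using $h''(x)=2\hat h'(x)+x\hat h''(x)$, we find that the second derivative is
\begin{multline*}
 \sum_{v\in e}\Big(-\psi_e^0(v)^2+\Gamma_sa_{e,v}|h''(p_{e,v})|+2\Gamma_ya_{e,v}t_{Z(e)}(v)+\big(\psi_e^0(v)-\phi_e(v)\big)^2\Big)z_v^2\\
 +|\Gamma_{ss}|\ip{s'_e}{z}^2+|\Gamma_{yy}|\ip{y'_e}{z}^2 .
\end{multline*}
Here $\|s'_e\|^2\leq2s_e$ and $\|y'_e\|^2\leq y_e$.
By \eqref{eq:Omega}, there is $R_0\succeq0$ with $\tr R_0\leq C\gamma^2(1+\Omega)$ and
\begin{equation}
\label{eq:omega2}
 \expt(\ln\omega_e)''=-\expt\sum_v\psi_e^0(v)^2z_v^2+z^\top(T+R_0)z .
\end{equation}

Next we differentiate $K$.
For $v\in e$ let
\[
 \pi'_e(v)=\frac{\zeta(p_{e,v})}{\kappa_e}\sum_{e'\sim e,\ e'\ni v}\mu(e'),\qquad
 \chi_e(v)=\frac{\eta\sqrt{\sigma_v}}{p_{e,v}+p_0}\,\pi'_e(v)\leq\eta\,\pi'_e(v)\phi_e(v),
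\]
with $\chi_e=0$ outside $e$, and put $\Delta_e=\sum_v\chi_e(v)\phi_e(v)z_v^2$.
As $\sum_v\pi'_e(v)\leq1$, we have $\ip{\chi_e}{z}^2\leq\eta\Delta_e$.
Moreover,
\[
 \sum_{e'}\frac{\dot K(e,e')\mu(e')}{\kappa_e}=-c(e)\ip{\chi_e}{z},\qquad
 \sum_{e'}\frac{\ddot K(e,e')\mu(e')}{\kappa_e}\leq(1+\eta)\Delta_e .
\]
Define $\psi_e=\psi_e^0-\alpha_e\chi_e=(1+o(1))\phi_e$ and $F_e=c(e)\ip{\psi_e}{z}$.

The first derivative of $\Phi$ is $\expt[F_e+\gamma^2\dot D_e]$, and it vanishes for all $z$.
So for each $v$,
\[
 \expt\,c(e)\big(\psi_e(v)-\gamma^2\sqrt{\sigma_v}\,t_{Z(e)}(v)^2\big)=0.
\]
Since $t_Z\leq r_Z$, we have $\expt\sqrt{\sigma_v}\,t_{Z(e)}(v)^2\leq\expt\,\phi_e(v)$.
It follows that $m^c=(1+o(1))m$.
Consequently
\[
 \kappa_e=(1+o(1))\ip{\phi_e}{m^{-c(e)}}+\mu(e)/\ell=(1+o(1))d_e,
\]
and $\pi'_e=(1+o(1))\pi_e$.
Define $\xi_e$ by
\[
 -\alpha\,c(e)\ip{\xi_e}{z}=F^*_e:=\sum_{e'}\frac{\alpha_{e'}\mu(e')}{\kappa_{e'}}\big(F_{e'}K(e',e)+\dot K(e',e)\big).
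\]
As $|\zeta'(p_{e',v})|\sqrt{\sigma_v}\leq2\eta\,\phi_{e'}(v)$, a clause $e'\sim e$ contributes $(1+o(1))\frac{\alpha_{e'}}{\alpha}x_{e'}|e\cap e'|\phi_{e'}$ to $\xi_e$.
The clause $e$ itself contributes $O(1/\ell)x_e\psi_e$.
This proves (a).

Let $\mu(e)\delta_e$ be the velocity of the maximizer, and let a bar denote the conditional expectation given $Z(e)$.
The second derivative of $\Phi$ equals that of $\Psi$ when $p$ and $\mu$ both move linearly.
With $\lambda_e=\dot\kappa_e/\kappa_e$ for this joint motion,
\begin{multline*}
 0\leq\expt\Big[-\delta_e^2+2\delta_e\,c(e)\ip{\psi^0_e}{z}+(\ln\omega_e)''
 +\alpha_e\big(2\delta_e\lambda_e-\lambda_e^2+\ddot\kappa_e/\kappa_e\big)\\
 -\gamma\bar\delta_e^2+2\gamma^2\bar\delta_e\dot D_e\Big].
\end{multline*}
Put $\delta'_e=\delta_e-F_e$ and use $2\delta_e\lambda_e-\lambda_e^2\leq2F_e\lambda_e+\delta_e'^2$.
After expanding $\dot\kappa_e$ and $\ddot\kappa_e$ we obtain
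\begin{multline*}
 0\leq\expt\Big[F_e^2-(1-\alpha)\delta_e'^2+2\delta_eF^*_e+2\alpha_e\delta'_e\,c(e)\ip{\chi_e}{z}+(\ln\omega_e)''+\alpha_e(1+\eta)\Delta_e\\
 -\gamma\bar\delta_e^2+2\gamma^2\bar\delta_e\dot D_e\Big].
\end{multline*}
We insert \eqref{eq:omega2} and the three bounds
\begin{align*}
 2\alpha_e\delta'_e\,c(e)\ip{\chi_e}{z}&\leq\delta_e'^2/\ell+\alpha_e\ell\eta\Delta_e,\\
 \textstyle\sum_v\psi_e^0(v)^2z_v^2&\geq\textstyle\sum_v\psi_e(v)^2z_v^2+(2-o(1))\alpha_e\Delta_e,\\
 \expt\big[-\gamma\bar\delta_e^2+2\gamma^2\bar\delta_e\dot D_e\big]&\leq\expt\big[-\tfrac\gamma4\bar F_e^2+\gamma\delta_e'^2+2\gamma^3\dot D_e^2\big].
\end{align*}
The terms that still involve $\delta'_e$ satisfy
\[
 2\delta'_eF^*_e-(1-\alpha-\ell^{-1}-\gamma)\delta_e'^2\leq2\alpha\rho\ip{\xi_e}{z}^2,
 \qquad\rho:=\frac{\alpha}{2(1-\alpha-\ell^{-1}-\gamma)}.
\]
Let $R$ be $R_0$ plus the matrix of the form $2\gamma^3\expt\dot D_e^2$, whose trace is at most $2\gamma^3\Omega$.
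We arrive at
\[
 z^\top Qz\geq\tfrac\gamma4\,\expt\bar F_e^2+\tfrac12\,\expt\,\alpha_e\Delta_e\geq0 .
\]
Summing over $z=\one_v$ gives the bound on $\tr Q$, since each class has a single color and $\phi^c(v)^2\geq a_v^c$.
\end{proof}

\subsection{First bounds}

By Lemma \ref{lem:second}(a), for all $v$ and $c$,
\begin{equation}
\label{eq:diag}
 \sum_{c(e)=-c}\mu(e)\psi_e(v)^2B^c_{vv}=(1+o(1))\nu^c(v),\qquad W_vB^c_{vv}\leq\frac{2\nu^c(v)}{p_v^c}.
\end{equation}
Let $J=\expt\,\psi_e^\top\hat B_e\psi_e$.
All entries in this expression are nonnegative.
Keeping only the diagonal ones, as in \eqref{eq:diag}, we get $J\geq(1-o(1))\expt\,\alpha_e/\alpha\geq\epsilon$.
Also $\expt\ip{\psi_e}{\xi_e}\geq(1-o(1))J$ and $\expt\|\xi_e\|^2\leq(1+o(1))J$.
Since $2\alpha(1-\rho)>0.27$, it follows that $\tr Q\leq\tr T+\tr R-J/4$.
Comparing this with Lemma \ref{lem:second}(b), we find that $\theta\geq\epsilon/10$ and
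\begin{gather}
\label{eq:first}
 J+\expt\|\xi_e\|^2+\tr T+\tr Q\leq C\theta,\qquad\Omega=O(1/\gamma),\qquad\tr R=o(1),\\
\label{eq:bias}
 \sum_{c,v}\frac{\nu^c(v)}{p_v^c+p_0}=O(\ell^4).
\end{gather}

\begin{lemma}
\label{lem:tests}
\leavevmode
\begin{enumerate}
\item[(a)] If $0\preceq N\preceq I$, then $\expt\,\psi_e^\top N\psi_e\leq C\theta+2\tr(WN)$.
\item[(b)] If $N$ has zero diagonal, $\|N\|=o(1)$ and $\sum_{u,v}(W_u+W_v)N_{vu}^2=o(1)$, then $\expt\,\psi_e^\top N\psi_e=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), note that
\[
 \expt[\psi_e^\top N\psi_e-2\alpha\psi_e^\top N\xi_e]-\tr(WN)\leq\tr(QN)\leq\tr Q,
\]
and that $2\alpha\psi_e^\top N\xi_e\leq\frac12\psi_e^\top N\psi_e+2\|\xi_e\|^2$.

In (b) we may assume that $N$ is symmetric and nonzero.
Part (a) for $N^2/\|N\|^2$ gives $\expt\|N\psi_e\|^2=o(1)$, so $\expt\,\xi_e^\top N\psi_e=o(1)$.
The matrices $Q$, $T$, $R$ and $\expt\,\xi_e\xi_e^\top$ are positive semidefinite with bounded traces, so their products with $N$ have trace $o(1)$.
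As $\tr(WN)=0$, the claim follows from the definition of $Q$.
\end{proof}

The next lemma is the reason for introducing markings.

\begin{lemma}
\label{lem:clean}
Let $\mathcal F$ be a family of distributions on the short clauses of color $c$, with $\ln|\mathcal F|=O(\ell^{54})$.
There is a set $\mathcal D$ of clauses with $\mu(\mathcal D)=o(1)$ such that for every $\lambda\in\mathcal F$,
\[
 \sum_{v\in V^*}a_v^c\,\lambda(\{e\notin\mathcal D:v\in e\})^2\leq\gamma^{-2}.
\]
\end{lemma}
\begin{proof}
Write $\|r\|_a^2=\sum_va_v^cr(v)^2$, and treat each $\lambda$ separately.
Let $r(v)$ be the $\lambda$-measure of the clauses that contain $v$ and have not been deleted.
While $\|r\|_a^2>\gamma^{-2}$, delete all clauses of color $c$ with $\sum_{v\in e}a_v^cr(v)\geq\frac12\|r\|_a^2$.
The new vector $r'\leq r$ satisfies $\|r'\|_a^2\leq\sum_va_v^cr'(v)r(v)\leq\frac12\|r\|_a^2$.
Initially $\|r\|_a^2\leq\exp(\ell^2)$, so there are at most $2\ell^2$ rounds.
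Let $\mathcal D$ consist of the clauses deleted for some $\lambda$.

Let $\mathcal D'=\{e\in\mathcal D:\gamma^2y_e\leq0.01\}$.
By \eqref{eq:Omega} and \eqref{eq:first}, $\mu(\mathcal D\setminus\mathcal D')=O(\gamma)$.
We now change the marking.
For every vector $r$ used in a round, open a new class with $t=r/(8\gamma^2\|r\|_a^2)$ on $V^*$ and $t=0$ elsewhere.
Move each clause of $\mathcal D'$ to the class of one vector that deleted it.
For such a clause, $\exp(-\gamma^2y_e)+\gamma^2D_e$ drops from at least $0.99$ to at most $\exp(-\frac1{16})+\frac1{64}<0.96$.
Under any distribution, $\Ent(Z(e))$ grows by $O(\ell^{54})$.
By \eqref{eq:strong} and the Gibbs inequality, the potential changes by at most
\[
 O(\gamma\ell^{54})+\max_{\mu'}\big(-0.03\mu'(\mathcal D')-\tfrac13\KL(\mu'\|\mu)\big)\leq O(\ell^{-6})-\mu(\mathcal D')/40 .
\]
It cannot decrease, so $\mu(\mathcal D')=o(1)$.
\end{proof}

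\subsection{Light vertices}

A vertex $v\in V^*$ is \emph{light} if $\epsilon\leq p_v\leq1-\epsilon$ and $x_v^++x_v^-\leq\gamma^4$.
Let $L$ be the set of light vertices and let $U=V^*\setminus L$.
For $u\in L$ we have $\phi^\pm(u)=\Theta(1)$ and $W_u=O(m_u)$.
The following proposition provides the perturbation that we use on $L$.

\begin{prop}
\label{prop:light}
There is a matrix $\Pi$ with $0\preceq\Pi\preceq P_L$ such that
\begin{enumerate}
\item[(a)] $\tr(W(P_L-\Pi))=o(1)$, and $G:=\expt\,\psi_e^\top(P_L-\Pi)\psi_e\leq C\theta$;
\item[(b)] $\expt\|B_e\Pi\psi_e\|^2=o(1)$ and $\expt\,\psi_e^\top B_e\Pi B_e\psi_e=o(1)$;
\item[(c)] $\expt\,\psi_e^\top P_XB_e\Pi\psi_e\geq\nu(X\cap L)-o(1)$ for every $X\subseteq V^*$.
\end{enumerate}
\end{prop}

We first treat one color $c$, and we omit it from $B^c$, $\phi^c$ and $x_v^c$.

\subsubsection{Types}

Call a short clause of color $c$ \emph{ordinary} if $d_e\geq\exp(-\ell^3)$.
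By \eqref{eq:floor}, the other short clauses of color $c$ have measure $o(1)$.
Let $\tilde x_v\leq x_v$ be the sum of $x_e$ over the ordinary clauses containing $v$.
Call $v$ \emph{rare} if $\tilde x_v<\exp(-\ell^4)$.
At most $\exp(\ell^4+\ell^3+\ell^2)$ vertices are not rare.

We divide the ordinary clauses, if there are any, into types by pinning.
Draw $e$ from $\mu$ conditioned on being ordinary, and let $j=\lfloor\ell^{30}\ln d_e\rfloor$.
As $d_e\leq2|e|$, there are $O(\ell^{33})$ values of $j$.
Draw $v_1,v_2,\ldots$ independently from $\pi_e$, replacing every rare vertex by a symbol $*$.
For $n=\lceil\ell^{50}\rceil$, the chain rule for mutual information gives
\[
 \sum_{i=0}^{n-1}I(v_{i+1};v_{n+1}\mid j,v_1,\ldots,v_i)\leq\Ent(v_{n+1})\leq2\ell^4 .
\]
Fix $i$ whose term is at most $2\ell^{-46}$, and call $Y=(j,v_1,\ldots,v_i)$ the \emph{type}.
There are $\exp(O(\ell^{54}))$ types.
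By Pinsker's inequality, the mean over $Y$ of
\[
 \sum_{u,v\text{ not rare}}\big|\Cov(\pi_e(u),\pi_e(v)\mid Y)\big|
\]
is at most $2\ell^{-23}$.

Split every ordinary clause into copies, one for each type, dividing $\mu(e)$ and $x_e$ in proportion to $\prob[Y\mid e]$.
This does not change $B$, and it lets us regard the types as disjoint sets of clauses.
Define
\begin{gather*}
 x(Y)=\sum_{e\in Y}x_e,\qquad d_Y=\frac{\mu(Y)}{x(Y)},\qquad\bar\phi_Y=\frac1{x(Y)}\sum_{e\in Y}x_e\phi_e,\\
 \Sigma_Y=\sum_{e\in Y}x_e\phi_e\phi_e^\top-x(Y)\bar\phi_Y\bar\phi_Y^\top\succeq0 .
\end{gather*}
Then $\ip{\bar\phi_Y}{m}=d_Y$, and $d_e=(1+O(\ell^{-30}))d_Y$ for $e\in Y$.
The bound on covariances becomes
\begin{equation}
\label{eq:pin}
 \sum_Y\frac1{d_Y}\sum_{u,v\text{ not rare}}m_um_v|\Sigma_Y(v,u)|=O(\ell^{-23}).
\end{equation}

We apply Lemma \ref{lem:clean} to two kinds of distributions, both proportional to $x_e$: one on each type, and one on the ordinary clauses through each vertex that is not rare.
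Let $\mathcal D$ be the resulting set, a copy being in $\mathcal D$ when its original is.

\subsubsection{The decomposition}

For a type $Y$ and $u\in L$, call the pair $(Y,u)$ \emph{thin} if $u$ is rare or $m_u\geq\gamma^3d_Y$.
Any other pair is \emph{regular} if
\begin{equation}
\label{eq:regular}
 \sum_{v\text{ not rare}}m_v|\Sigma_Y(v,u)|\leq\ell^{-10}\sum_{e\in Y}\mu(e)\phi_e(u),
\end{equation}
and \emph{irregular} if not.
For $e\in Y$ define a vector $f_e$ supported on $L$ by
\[
 f_e(u)=\begin{cases}0&\text{if $(Y,u)$ is thin,}\\ \bar\phi_Y(u)&\text{if $(Y,u)$ is regular,}\\ \phi_e(u)&\text{if $(Y,u)$ is irregular.}\end{cases}
\]
For the short clauses of color $c$ that are not ordinary, let $f_e=P_L\phi_e$.
Put $g_e=P_L\phi_e-f_e$ and $M=\sum_ex_e\phi_eg_e^\top$.
This sum, and those in $\Gr(f)$ and $\Gr(g)$, run over the short clauses of color $c$ with weights $x_e$.

\begin{lemma}
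\label{lem:dec}
\leavevmode
\begin{enumerate}
\item[(a)] $\tr(W\Gr(f))=o(1)$.
\item[(b)] $\|\Gr(g)\|=o(1)$.
\item[(c)] $\sum_{u\in L}W_u\|B\one_u\|^2=o(1)$.
\item[(d)] $\sum_{c(e)=-c}\mu(e)\,\psi_e^\top P_XM\psi_e\geq\nu^c(X\cap L)-o(1)$ for every $X\subseteq V^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) It suffices to bound $\sum_ex_e\sum_um_uf_e(u)^2$.
A clause that is not ordinary contributes $O(\mu(e))$.
The irregular pairs contribute $O(\ell^{-13})$, by \eqref{eq:pin}.
For the regular pairs write $\bar\phi_Y(u)=\phi(u)(r'(u)+r''(u))$, where $r''$ comes from the clauses in $\mathcal D$ and $r'$ from the others.
By Lemma \ref{lem:clean}, $\sum_{u\in L}r'(u)^2=O(\gamma^{-2})$.
Since $m_u<\gamma^3d_Y$ and $(r'+r'')^2\leq2r'^2+2r''$, the regular pairs of type $Y$ contribute $O(\gamma\mu(Y)+\mu(Y\cap\mathcal D))$.
The total is $o(1)$.

(b) Split $g_e$ into three parts: on the regular pairs, on the rare vertices, and on the remaining thin pairs.
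Call the first part $g'_e$.
The entry $(v,u)$ of $\Gr(g')$ is the sum of $\Sigma_Y(v,u)$ over the types for which both pairs are regular.
By \eqref{eq:regular} and Lemma \ref{lem:matrix}(b),
\begin{equation}
\label{eq:gprime}
 \|\Gr(g')\|\leq\ell^{-10}.
\end{equation}
If every vector of a family has at most $s$ nonzero coordinates, then the norm of its matrix $\Gr$ is at most $s$ times the largest diagonal entry.
For the second part this gives $O(\exp(\ell^2-\ell^4))$.
The third part has $O(\gamma^{-3})$ nonzero coordinates, because $d_e=\ip{\phi_e}{m}$.
Its diagonal entries are $O(\gamma^4)$, so its norm is $O(\gamma)$.

(c) Let $B=B'+B''$, where $B'$ comes from the ordinary clauses outside $\mathcal D$.
We have $\|B''\one_u\|^2\leq B''_{uu}$ and $\sum_{u\in L}m_uB''_{uu}=o(1)$, so it remains to treat $B'$.
Write $B'_{vu}=\phi(u)\phi(v)\tilde x_ur_u(v)$.
The sum $\sum_va_v^cr_u(v)^2$ is at most $\exp(\ell^2)$, and at most $\gamma^{-2}$ if $u$ is not rare.
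Whether or not $u\in L$ is rare, we get
\[
 \sum_{v:\,p_v^c\geq\gamma}(B'_{vu})^2=O(\tilde x_u^2/\gamma)\sum_va_v^cr_u(v)^2=O(\gamma x_u).
\]
As $\sum_{u\in L}m_ux_u=O(1)$, these rows contribute $O(\gamma)$.
For any row $v$ we have $B_{vu}=O(x_v\phi(v))$ when $u\in L$, and $\sum_um_uB_{vu}\leq m_v$.
So the row contributes $O(\nu^c(v))$.
By \eqref{eq:bias}, the rows with $p_v^c<\gamma$ contribute $O(\gamma\ell^4)$ in total.

(d) For $u\in L$ we have $M_{uu}=B_{uu}-\Gr(f)_{uu}$.
By \eqref{eq:diag} and (a), the diagonal of $M$ contributes $\nu^c(X\cap L)-o(1)$.
The thin pairs add nonnegative amounts to the entries of $M$.
The regular pairs add the matrix $M'=\sum_ex_e\phi_eg_e'^\top$, and
\[
 M'_{vu}=\sum_{Y:\,(Y,u)\text{ regular}}\Sigma_Y(v,u)\geq-\bar M_{vu},\qquad
 \bar M_{vu}:=\sum_{Y:\,(Y,u)\text{ regular}}x(Y)\bar\phi_Y(v)\bar\phi_Y(u).
\]
Let $N_{vu}=\max(0,-M'_{vu})$.
This matrix has zero diagonal, and it is enough to prove that $\sum_{c(e)=-c}\mu(e)\psi_e^\top N\psi_e=o(1)$.

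Since $\sum_u\bar M_{vu}=O(\exp(\ell^2))x_v\phi(v)$, row $v$ adds $O(\exp(\ell^2))\nu^c(v)$ to this sum.
By \eqref{eq:bias}, the rows with $p_v^c<p_0$ add $o(1)$, and we replace them by zeros.
All terms are nonnegative, so it remains to check the assumptions of Lemma \ref{lem:tests}(b).

Consider the rows that are not rare.
They satisfy $\sum_vm_vN_{vu}\leq\ell^{-10}m_u$ by \eqref{eq:regular}, and
\[
 \sum_uN_{vu}m_u\leq\sum_Yx(Y)\bar\phi_Y(v)d_Y\leq2m_v.
\]
So they form a matrix of norm at most $2\ell^{-5}$.
Let $P$ be the projection onto the rare vertices with $p_v^c\geq p_0$.
The matrix $PN$ is bounded entrywise by $\sum_Yx(Y)P\bar\phi_Y\bar\phi_Y^\top$.
By Lemma \ref{lem:matrix}(a) and $\Sigma_Y\succeq0$,
\[
 \|PN\|^2\leq\Big\|\sum_{e\text{ ordinary}}x_eP\phi_e\phi_e^\top P\Big\|\leq\exp(\ell^2-\ell^4)/p_0=o(1).
\]
Hence $\|N\|=o(1)$.
Lemma \ref{lem:matrix}(a) and \eqref{eq:gprime} also give
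\[
 \sum_uN_{vu}^2\leq\sum_u(M'_{vu})^2\leq\ell^{-10}B_{vv},\qquad
 \sum_vN_{vu}^2\leq\sum_v\bar M_{vu}^2\leq\Gr(f)_{uu}.
\]
By \eqref{eq:diag} and \eqref{eq:bias}, the sum of $W_vB_{vv}$ over the rows with $p_v^c\geq p_0$ is $O(\ell^4)$.
Together with (a), this yields $\sum_{u,v}(W_u+W_v)N_{vu}^2=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:light}]
Let $S$ be the sum over both colors of $\Gr(f)+P_LB^2P_L$.
By Lemma \ref{lem:dec}(a) and (c), $\tr(WS)=o(1)$.
Put
\[
 \tau=\ell^{-1}+\sqrt{\tr(WS)}=o(1),\qquad\Pi=P_L(I+S/\tau)^{-1}.
\]
Then $0\preceq P_L-\Pi\preceq S/\tau$, and (a) follows from Lemma \ref{lem:tests}(a).

Let $n_e=\Pi\psi_e$ and $b_e=P_L\psi_e-n_e=Sn_e/\tau$.
Then $G=\expt[\|b_e\|^2+n_e^\top Sn_e/\tau]$, so $\expt\,n_e^\top Sn_e=o(1)$.
This gives the first claim of (b).
For the second, $P_LBP_L\preceq2\Gr(f)+2\Gr(g)$ implies $\|\Pi^{1/2}B\Pi^{1/2}\|\leq2\tau+o(1)$.
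Hence $B\Pi B\preceq o(1)B$, and $\expt\,\psi_e^\top B_e\psi_e\leq J$ is bounded.

For (c), take $f$, $g$ and $M$ of the color opposite to that of $e$.
Then
\[
 \psi_e^\top P_XB_en_e=\psi_e^\top P_XM\psi_e+\sum_{e'}x_{e'}\ip{P_X\psi_e}{\phi_{e'}}\big(\ip{f_{e'}}{n_e}-\ip{g_{e'}}{b_e}\big).
\]
By nonnegativity, $\psi_e^\top P_XB_eP_X\psi_e\leq\psi_e^\top\hat B_e\psi_e$.
By Lemmas \ref{lem:matrix}(a) and \ref{lem:dec}(b), the last sum has mean absolute value at most
\[
 \sqrt J\,\Big(\sqrt{\expt\,n_e^\top Sn_e}+o(1)\sqrt G\Big)=o(1).
\]
Lemma \ref{lem:dec}(d) completes the proof.
\end{proof}

\subsection{A direction of descent}
\label{sec:descent}

\begin{proof}[Proof of Proposition \ref{prop:min}]
Let $\Theta=\Pi+\frac1{1-\rho}P_U$, so that $0\preceq\Theta\preceq5I$.
We show that $\tr(Q\Theta)<0$, which contradicts $Q\succeq0$.
We keep the notation $n_e$, $b_e$ of the last proof, and recall that $\expt\|b_e\|^2\leq G\leq C\theta$.

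The matrix $\expt\,\psi_e\psi_e^\top-W$ has zero diagonal.
By Proposition \ref{prop:light}(a), its product with $\Theta$ has trace $-G+o(1)$.
If $v\in U$ and $T_{vv}\neq0$, then $\epsilon\leq p_v\leq1-\epsilon$, so $x_v^++x_v^->\gamma^4$ and $T_{vv}=O(\gamma^5m_v)=O(\gamma\nu(v))$.
Therefore $\tr((T+R)\Theta)\leq\tr T+o(1)$.

Next we replace $\xi_e$ by $B_e\psi_e$.
Up to the error in Lemma \ref{lem:second}(a), the difference $\xi'_e=\xi_e-B_e\psi_e$ is the nonnegative vector $(\hat B_e-B_e)\psi_e$.
Hence $\expt\|\xi'_e\|^2\leq C\epsilon\theta$.
Since $0\leq\Theta\psi_e+b_e\leq5\psi_e$, we also have
\[
 \expt\ip{\Theta\psi_e}{\xi'_e}\geq-\expt\ip{b_e}{\xi'_e}-o(1)\geq-C\sqrt\epsilon\,\theta.
\]
Altogether,
\begin{equation}
\label{eq:final}
 \frac{\tr(Q\Theta)}{2\alpha}\leq\frac{\beta\theta}{\alpha}-\frac{G}{2\alpha}
 -\expt\big[\psi_e^\top\Theta B_e\psi_e-\rho\,\psi_e^\top B_e\Theta B_e\psi_e\big]+C\sqrt\epsilon\,\theta .
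\end{equation}

By Proposition \ref{prop:light}(b), and (c) with $X=V^*$, the summand $\Pi$ of $\Theta$ contributes at least $\nu(L)-o(1)$ to the expectation in \eqref{eq:final}.
The other summand contributes
\[
 \expt\,\psi_e^\top P_UB_e\psi_e+\frac{\rho}{1-\rho}\,\expt\big[\psi_e^\top P_UB_e\psi_e-\|P_UB_e\psi_e\|^2\big].
\]
The first term is at least $\nu(U)-o(1)$, by \eqref{eq:diag}.
In the second we replace $\psi_e$ by $\psi_e-n_e=P_U\psi_e+b_e$.
By Proposition \ref{prop:light}(b), and (c) with $X=U$, this increases the expectation by at most $o(1)$.
After the replacement, Lemma \ref{lem:matrix}(c) bounds it from below by $-\frac14\expt\|b_e\|^2\geq-G/4$.
As $\nu(L)+\nu(U)=\theta$, we conclude that
\[
 \frac{\tr(Q\Theta)}{2\alpha}\leq\Big(\frac\beta\alpha-1+C\sqrt\epsilon\Big)\theta+\Big(\frac{\rho}{4(1-\rho)}-\frac1{2\alpha}\Big)G .
\]
The first term is negative by the choice of $\epsilon$.
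The coefficient of $G$ tends to
\[
 \frac{\alpha_0}{4(2-3\alpha_0)}-\frac1{2\alpha_0}=\frac{\alpha_0^2+6\alpha_0-4}{4\alpha_0(2-3\alpha_0)},
\]
which is negative because $\alpha_0<\sqrt{13}-3$.
So $\tr(Q\Theta)<0$ for large $k$.
\end{proof}

\section{Remarks}

\subsection{The exponent}

Erd\H{o}s and Lov\'asz \cite{EL75} suggested that $m(k)$ has order $k2^k$.
The natural goal in the nonuniform problem is therefore $g(k)\geq k^{1-o(1)}$.
We could neither prove nor disprove this.
Our argument loses on the vertices of $U$, whose fluctuations are not suppressed.
Moving them is profitable in our estimates only if $\rho<1$, that is, if $\alpha<2/3$.
Their effect on the light vertices is then charged to the gain $G$, and this lowers the limit to $\sqrt{13}-3$.

\subsection{Algorithms}

The bound of \cite{DGK18} comes with an efficient randomized coloring procedure.
Our proof uses a global minimum of the potential over both colorings and markings, and it does not provide such a procedure.

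\end{document}
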